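\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\b{\mathfrak b}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\gl{\mathfrak{gl}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cJ{\mathcal J}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\bar{\overline}
\def\sub{\subseteq}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\Aut{\operatorname{Aut}}
\def\End{\operatorname{End}}
\def\len{\operatorname{length}}
\def\ord{\operatorname{ord}}
\def\Re{\operatorname{Re}}
\def\Spec{\operatorname{Spec}}
\def\tr{\operatorname{tr}}

\title{On Schwartz densities on moduli stacks of parabolic bundles}
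\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple group and $C$ a smooth projective curve of genus $g$ over a
non-archimedean local field of characteristic zero. Let $\cM$ be the stack of
$G$-bundles on $C$ with Borel reductions at $m$ points, and assume that $2g-2+m>0$.
We prove that Schwartz half-densities on $\cM$ are square integrable. We also prove
that, for $\Re\kappa\ge 1/2$, Schwartz $\kappa$-densities are given on the very
stable locus by absolutely convergent integrals, and are locally constant there.
For $m=0$ these statements were conjectured by Braverman and Kazhdan.
For split $G$ we obtain a classification of when square integrability holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic zero, let $C$ be a smooth
projective geometrically connected curve of genus $g$ over $F$, and let $G$ be a
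connected semisimple group over $F$. We fix distinct points $x_1,\dots,x_m\in C(F)$,
where $m\ge0$. We write $\cM$ for the stack of $G$-bundles on $C$ with a Borel
reduction at each $x_j$, and $\omega_\cM$ for its canonical line bundle.

In the analytic Langlands programme, Hecke operators are studied on two spaces.
Etingof, Frenkel and Kazhdan \cite{EFK} use the Hilbert space of square integrable
half-densities on the stable locus. Braverman and Kazhdan \cite{BK} use the Schwartz
space of the whole stack, which we now recall.

By a {\em chart} we mean a smooth morphism $f:X\to\cM$ from an affine $F$-variety.
For $\kappa\in\mathbb C$, let $\cS_\kappa(f)$ be the space of locally constant,
compactly supported sections of $|\omega_X|\otimes|f^*\omega_\cM|^{\kappa-1}$ on $X(F)$.
The space of Schwartz $\kappa$-densities on $\cM$ is spanned by the images of the
spaces $\cS_\kappa(f)$. The value of $\phi\in\cS_\kappa(f)$ at $E\in\cM(F)$ ought to be
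\begin{equation} \label{e:value}
f_!\phi(E)=\int_{X_E(F)}\phi \ \in\ |\omega_{\cM,E}|^\kappa,
\end{equation}
where $X_E$ is the fibre of $f$ over $E$. Since $\cM$ is not separated, the integrand
need not have compact support, and convergence is a real issue.

For $g\ge2$ and $m=0$, Braverman and Kazhdan conjectured in \cite[Section 3]{BK} that
\eqref{e:value} defines a locally constant function on the very stable locus when
$\Re\kappa\ge1/2$, and that this function is square integrable when $\kappa=1/2$.
Square integrability in the presence of marked points was conjectured in the setting
of \cite{EFK}. The first assertion was proved for bundles of rank $2$ by Braverman,
Kazhdan and Polishchuk, see \cite{BKP} and the references there. Kazhdan and
Polishchuk \cite{KP} proved square integrability for $G=\mathrm{PGL}_2$,
$C=\mathbb P^1$ and $m\ge3$. We know of no earlier result for groups of higher rank.

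Our main theorem gives square integrability in general. In it, $\cM^\circ$ denotes the
open substack of objects with finite automorphism group.

\begin{theorem} \label{T:main}
Suppose that $2g-2+m>0$. Let $f_i:X_i\to\cM$ be charts and let
$\phi_i\in\cS_{1/2}(f_i)$, for $i=1,2$. Then the density $\phi_1\bar{\phi_2}$ on
$(X_1\times_\cM X_2)(F)$ is absolutely integrable. Consequently, every Schwartz
half-density on $\cM$ is square integrable over $\cM^\circ(F)$.
\end{theorem}

Following Laumon \cite{La}, a point of $\cM$ is called {\em very stable} if it has no
nonzero nilpotent Higgs field; this is an open condition.

\begin{theorem} \label{T:verystable}
Suppose that $2g-2+m>0$ and $\Re\kappa\ge1/2$. Let $f$ be a chart and let
$\phi\in\cS_\kappa(f)$. Then \eqref{e:value} converges absolutely for every very
stable $E\in\cM(F)$, and $f_!\phi$ is locally constant on the very stable locus.
\end{theorem}

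The numerical hypothesis is the right one, as the next theorem shows.

\begin{theorem} \label{T:class}
Let $G\ne1$ be split. Then the densities $\phi_1\bar{\phi_2}$ in Theorem \ref{T:main}
are all absolutely integrable if and only if $2g-2+m>0$.
\end{theorem}

Our approach has a parallel in the analysis of the commuting variety of a parabolic
subalgebra by Goddard and Goodwin in \cite{GG}. They cut a variety of pairs into strata.
The dimension of a stratum is at most that of the main component, less a semisimple
rank, plus a modality for nilpotent elements. So the problem becomes whether the
modality is outweighed by the loss. Their Lie algebra calculations are justified by
passing to $\gl_n$ with its trace form, an idea going back to Richardson \cite{Ri}.

The fibre product $X_1\times_\cM X_2$ is a variety of pairs of the same kind: for
$X_1=X_2$, its restriction to the diagonal consists of bundles with an automorphism.
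The strata that matter to us lie at infinity, and each determines two bundles over a
discrete valuation ring that agree generically. Riemann--Roch gives a loss
proportional to $2g-2+m$. Against this stands the number of moduli of the points of
the curve where the relative position of the two bundles jumps. For vector bundles,
these are the moduli of a nilpotent matrix over a power series ring. We show that
this modality never exceeds the further loss caused by the same points, by means of
the trace form on $\gl(\g)$. This is Theorem \ref{T:trace}, and Remark
\ref{R:modality} makes the comparison precise.

We close the introduction with some remarks on related work and on our hypotheses.
When $g=0$, the contribution of the trivial bundle to Theorem \ref{T:main} is the
integral over $G(F)$ of the $m$th power of Harish-Chandra's function $\Xi$. For linear
actions of reductive groups, integrability of matrix coefficients is governed by
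inequalities between weights, as in the work of Benoist and Kobayashi \cite{BeK}.
Proposition \ref{P:boundary} can be seen as a global inequality of this type.
The compactification in Section \ref{S:verystable} is a variant of Drinfeld's
compactification of the diagonal, see \cite{Sc}, and is built from the Grassmannian
model of the wonderful compactification \cite{DP}.

We need characteristic zero for resolution of singularities and for the Killing form,
and we prove nothing in positive characteristic. Over $\mathbb R$ and $\mathbb C$, our
proof of the first assertion of Theorem \ref{T:main} applies unchanged to continuous
$\phi_i$ of compact support. We do not address the boundedness of Hecke operators.

\section{Fibre products, densities and boundary divisors} \label{S:densities}

Let $f_1:X_1\to\cM$ and $f_2:X_2\to\cM$ be charts, and let $Y=X_1\times_\cM X_2$.
The diagonal of $\cM$ is affine, so $Y$ is a smooth variety, possibly disconnected,
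which is affine over $X_1\times X_2$. Suppressing pullbacks, we have
$$
\omega_Y=\omega_{X_1}\otimes\omega_{X_2}\otimes\omega_\cM^{-1}.
$$
The last factor can be pulled back from either side. Let $\omega_i$ and $e_i$ be local
generators of $\omega_{X_i}$ and $f_i^*\omega_\cM$. They give two nowhere vanishing top
forms $\Omega_i=\omega_1\omega_2e_i^{-1}$ on $Y$, defined locally over $X_1\times X_2$.

A {\em completion} of $Y$ is a smooth variety $\bar Y$, proper over $X_1\times X_2$,
that contains $Y$ as the complement of a simple normal crossings divisor. Completions
exist by the theorems of Nagata and Hironaka. For a component $D$ of the boundary we set
$$
a_i(D)=1+\ord_D\Omega_i .
$$
These integers do not depend on the choice of generators. The following lemma reduces
our theorems to algebraic geometry.

\begin{lemma} \label{L:criterion}
Let $\bar Y$ be a completion of $Y$.
\begin{itemize}
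\item[(a)] Suppose that $a_1(D)+a_2(D)>0$ for all $D$. Then $\phi_1\bar{\phi_2}$ is
absolutely integrable on $Y(F)$ for all $\phi_i\in\cS_{1/2}(f_i)$.
\item[(b)] Suppose that $\bar Y$ and all intersections of boundary components are smooth
over $X_1$, and that $\Re(\kappa a_1(D)+(1-\kappa)a_2(D))>0$ for all $D$. Then for
$\phi\in\cS_\kappa(f_2)$ the integral $f_{2!}\phi(f_1(x))$ converges absolutely and is
locally constant in $x\in X_1(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a point of $\bar Y(F)$ choose coordinates $t_j$ that include equations for the
boundary components $D_j$ through the point. Then $|\Omega_i|$ is a locally constant
multiple of $\prod_j|t_j|^{a_i(D_j)-1}|dt|$.

In (a), the density is a locally constant multiple of $|\Omega_1\Omega_2|^{1/2}$, so it is
locally integrable on $\bar Y(F)$. Its support is compact by properness.

In (b), the integrand is a locally constant multiple of
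$|\Omega_1|^\kappa|\Omega_2|^{1-\kappa}|\omega_1|^{-1}|e_1|^\kappa$.
Over a compact open subset of $X_1(F)$, its support in $\bar Y(F)$ is a disjoint union of
finitely many compact open boxes. By the smoothness assumption we may choose them so that
the map to $X_1$ is a coordinate projection, the equations of the boundary are among the
fibre coordinates, and the integrand is a constant times a product of powers of their
absolute values. The exponents have real part greater than $-1$, and the claim follows.
\end{proof}

\section{Notation for parabolic bundles} \label{S:notation}

Geometric statements are checked over an algebraic closure $k$ of $F$.
We write $\g$ for the Lie algebra of $G$, $n=\dim\g$, and $\langle\cdot,\cdot\rangle$ for
the Killing form.

For $E\in\cM$, let $\g_E$ be the adjoint bundle. Let $\p_E\sub\g_E$ be the sheaf of sections
whose value at each $x_j$ lies in the given Borel subalgebra. The tangent complex of $\cM$
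is $R\Gamma(C,\p_E)[1]$, so that $\omega_\cM=\det R\Gamma(C,\p_E)$. A {\em Higgs field}
is a homomorphism $\p_E\to\omega_C$. Using the Killing form we view it as a rational
section of $\g_E\otimes\omega_C$, so it makes sense to say that it is nilpotent.

Let $U$ be an affine scheme over $X_1\times X_2$, with a function $\tau$ and a lift of
$U^*=\{\tau\ne0\}$ to $Y$. In our applications $U$ is either an open subset of a normal
variety containing $Y$, or the spectrum of a complete discrete valuation ring at a boundary
divisor. In both cases vector fields on $Y$ act on functions on $U^*$.

On $C\times U$ we have two bundles $E_1$ and $E_2$, with sheaves $\p_i\sub\g_i$.
They are identified over $U^*$, and we write $\p=\p_1[1/\tau]=\p_2[1/\tau]$.
Let $T_i$ be the module of sections over $U$ of the pullback of $T_{X_i}$.
As $f_i$ is smooth, the Kodaira--Spencer map $T_i\to H^1(C\times U,\p_i)$ is surjective.

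Let $\partial$ be a section of $T_Y$ over $U^*$ whose components $v_i$ lie in $T_i$.
Locally on $C\times U$ we can lift $v_i$ to a regular section $\nabla^i$ of the Atiyah
sheaf of $E_i$ and its reductions. Thus $\nabla^i$ is a connection along $\partial$ that
respects the bracket and the Borel subalgebras at the $x_j$. It is unique up to a section of
$\p_i$, and the difference $\nabla^1-\nabla^2$ is a local section of $\p$.
For a coherent sheaf $\cB$ with $\p_1+\p_2\sub\cB\sub\p$, we let $\Gamma(\cB)$ be the module
of all such $\partial$ for which $\nabla^1-\nabla^2$ lies in $\cB$ everywhere.

\begin{lemma} \label{L:tangent}
There is an exact sequence
$$
0\to H^0(C\times U,\cB)\to\Gamma(\cB)\to T_1\oplus T_2\to H^1(C\times U,\cB),
$$
in which the last map is induced by the difference of the Kodaira--Spencer maps.
\end{lemma}

\begin{proof}
A tangent vector to $Y$ is a pair $(v_1,v_2)$ together with an isomorphism between the two
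first order deformations that they define. Choose lifts $\nabla^i$ on the members of an
affine cover; these trivialize the deformations locally. The isomorphism is then the same
as the \v Cech $0$-cochain $\nabla^1-\nabla^2$ with values in $\p$. The only constraint on
this cochain is that its coboundary be the difference of the Kodaira--Spencer cocycles.
Requiring it to take values in $\cB$ gives the sequence.
\end{proof}

\section{Regularity of the trace pairing for a pair of lattices} \label{S:trace}

This section contains the local result that controls the modality. It is akin to the
isotropy of Mirkovi\'c--Vilonen cycles \cite{MV}, and the additivity of area used below is a
form of the Polyakov--Wiegmann identity.

Let $K$ be a field of characteristic zero, let $\cO=K[[z,t]]$ and let
$\hat\cO=K((z))[[t]]$. Fix continuous derivations $\partial$ and $\partial'$ of $\cO$
that preserve the ideal $(t)$. They extend to $\hat\cO$.
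Let $V$ be a free $\cO[1/t]$-module of finite rank. A {\em lattice} is a free
$\cO$-submodule $M$ with $M[1/t]=V$. We write $\hat M$ and $\hat V$ for the results of
tensoring with $\hat\cO$.

In this section a {\em connection} is a pair of additive operators on $\hat V$ satisfying
the Leibniz rule for $\partial$ and $\partial'$ respectively. Connections form an affine space
over $\End(\hat V)^2$. Any basis $(e_j)$ of $\hat V$ determines a connection that kills it.
This connection preserves the span of $(t^{m_j}e_j)$ for all integers $m_j$, because
$\partial$ and $\partial'$ preserve $(t)$.

\begin{theorem} \label{T:trace}
Let $M$ and $N$ be lattices. Let $\nabla^M$ and $\nabla^N$ be connections preserving $M$ and
$N$ respectively, and let $\nabla^*$ be a connection preserving both $\hat M$ and $\hat N$.
Write $\nabla^M-\nabla^*=(a,a')$ and $\nabla^N-\nabla^*=(b,b')$.
\begin{itemize}
\item[(a)] We have $\tr(ab')\in\hat\cO+\cO[1/t]$.
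\item[(b)] Suppose that $\partial z=\partial'z=0$, and that $\nabla^M$ and $\nabla^N$ preserve a
common full flag in $V/zV$. Then $\tr(ab')\in\hat\cO+z\cO[1/t]$.
\end{itemize}
\end{theorem}

\begin{proof}
We begin by joining $M$ to $N$. Multiplying $N$ by a power of $t$, we may assume that
$N\sub M$. The module $M/N$ is killed by a power of $t$ and has projective dimension at most
one. So it is a free $K[[z]]$-module of finite rank, on which $t$ acts nilpotently.
A full $t$-stable flag of direct summands gives a chain
$$
M=M_0\supset M_1\supset\dots\supset M_r=N, \qquad M_{i-1}/M_i\cong\cO/(t).
$$

Let $1\le i\le r$, and suppose inductively that $M_{i-1}$ is free. Write $M_i$ as the kernel of
a surjection $\lambda:M_{i-1}\to K[[z]]$. Take a basis $(e_j)$ of $M_{i-1}$, adapted modulo $z$
to the flag in case (b). Let $l$ be the first index such that $\lambda(e_l)$ is a unit, and
replace each other $e_j$ by $e_j-\lambda(e_j)\lambda(e_l)^{-1}e_l$. The new basis is still adapted
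to the flag, and $M_i$ has basis $te_l$ and $e_j$ for $j\ne l$. Let $\nabla_i$ be the connection
killing this basis of $M_{i-1}$. It preserves $M_{i-1}$ and $M_i$, and in case (b) also the flag.

Next take a basis $(e_j)$ of $\hat M_{i-1}$ such that $(t^{-m_j}e_j)$ is a basis of $\hat M_0$.
Carry out the same elimination over $\hat\cO$, choosing $l$ with $m_l$ maximal subject to
$\lambda(e_l)\ne0$. We obtain a basis adapted to all of $\hat M_0$, $\hat M_{i-1}$ and $\hat M_i$.
Hence there is a connection $\nabla_i^*$ preserving these three modules. Finally we set
$$
\nabla_0=\nabla_0^*=\nabla^M,\qquad \nabla_{r+1}=\nabla^N,\qquad \nabla_{r+1}^*=\nabla^*.
$$

The space $\End(\hat V)^2$ has the alternating form $(u,u')\wedge(v,v')=\tr(uv'-u'v)$.
Define the area of a closed polygon $(P_0,\dots,P_s)$ of connections to be the cyclic sum
$\sum_jP_j\wedge P_{j+1}$, computed from any origin. Area is additive when polygons are glued
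along edges. If all the vertices preserve a single $\hat M_i$, then the area lies in $\hat\cO$.

This applies to the quadrilaterals $(\nabla_i,\nabla_{i+1},\nabla_{i+1}^*,\nabla_i^*)$ for
$0\le i\le r$, whose vertices preserve $\hat M_i$. It also applies to
$(\nabla_0^*,\dots,\nabla_{r+1}^*)$, whose vertices preserve $\hat M_0$. These polygons glue
to give $(\nabla_0,\dots,\nabla_{r+1},\nabla^*)$, which therefore has area in $\hat\cO$.
Now cut off the triangle $(\nabla^*,\nabla^M,\nabla^N)$, which has area $\tr(ab'-a'b)$. We get
$$
\tr(ab'-a'b)\equiv-\Theta \pmod{\hat\cO},
$$
where $\Theta$ is the area of $(\nabla_0,\dots,\nabla_{r+1})$.

Let $\Psi=\tr((a-b)(a'-b'))$. Since $\tr(aa')$ and $\tr(bb')$ lie in $\hat\cO$, we have
$\Psi\equiv-\tr(ab'+a'b)$. Thus
\begin{equation} \label{e:area}
2\tr(ab')\equiv-\Theta-\Psi \pmod{\hat\cO}.
\end{equation}
Both $\Theta$ and $\Psi$ are sums of traces of products of components of the differences
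$\nabla_i-\nabla_j$. Each $\nabla_i$ preserves $V$, so $\Theta,\Psi\in\cO[1/t]$. This proves (a).

In case (b), reduce modulo $z$. The components of $\nabla_{i+1}-\nabla_i$ preserve both the flag
and $M_i/zM_i$. So they are triangular with diagonal entries in $K[[t]]$, and the same then holds
for all $\nabla_i-\nabla_j$. Hence $\Theta$ and $\Psi$ reduce to elements of $K[[t]]$, and (b)
follows from \eqref{e:area}.
\end{proof}

\section{On square integrability of Schwartz half-densities} \label{S:L2}

In this section we prove Theorem \ref{T:main}. Let $\bar Y$ be a completion of $Y$, and let $D$
be a boundary component over $k$. Let $K$ be an algebraic closure of $k(D)$, and let $R=K[[t]]$
be the corresponding unramified extension of the completed local ring at $D$.
We use the notation of Section \ref{S:notation} with $U=\Spec R$ and $\tau=t$.

The logarithmic vector fields at $D$ span an $R$-lattice $\Lambda$ in $T_Y\otimes K((t))$.
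Its elements act on $R$ by derivations preserving $(t)$, and their components lie in $T_1$ and
$T_2$. The value of $\Omega_i$ on a basis of $\Lambda$ has valuation $a_i(D)$.

Let $\cB\sub\p$ be the coherent sheaf generated by $\p_1$, $\p_2$ and the local sections
$\nabla^1-\nabla^2$ for $\partial\in\Lambda$. By construction $\Lambda\sub\Gamma(\cB)$. We define
$$
\cV_1=\cB/\p_1 \quad\text{and}\quad \cV_2=\cB/\p_2 .
$$
These sheaves are killed by a power of $t$, so we may regard them as coherent sheaves on $C_K$.
They are vector bundles on $C_K$, because $\p/\p_i$ is torsion free over $\cO_{C_K}$.

Write $\hat\g_i$ and $\hat\cB$ for the completions at the generic point of the special fibre,
which are modules over $K(C)[[t]]$. By the Cartan decomposition, we can trivialize $E_1$ and $E_2$
there so that their identification is $t^\mu$ for a cocharacter $\mu$. In these trivializations,
differentiating coordinates gives a connection $\nabla^*$ along $\partial$ that preserves the
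bracket, $\hat\g_1$ and $\hat\g_2$. All derivations of $\g$ are inner, so
$\nabla^i-\nabla^*\in\hat\g_i$. Therefore
\begin{equation} \label{e:generic}
\hat\cB=\hat\g_1+\hat\g_2,
\end{equation}
and both $\cV_1$ and $\cV_2$ have rank $d=\sum_{\alpha>0}|\alpha(\mu)|$.

We note that $d>0$. Otherwise the identification of $E_1$ with $E_2$ extends over the generic
point of the special fibre. Then it extends over $C_R$, as the scheme of isomorphisms is affine,
and it respects the reductions. This would give an $R$-point of $Y$, contrary to the
separatedness of $\bar Y$.

\begin{proposition} \label{P:boundary}
With this notation, we have
\begin{itemize}
\item[(a)] $a_1(D)+\chi(\cV_1)=a_2(D)+\chi(\cV_2)\ge0$, and
\item[(b)] $\chi(\cV_1)+\chi(\cV_2)\le-(2g-2+m)d$.
\end{itemize}
In particular, $a_1(D)+a_2(D)\ge(2g-2+m)d$.
\end{proposition}

\begin{proof}
By \eqref{e:generic}, the map $\p_1\oplus\p_2\to\cB$ has cokernel of finite length, so it is
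surjective on $H^1$. Thus the last map in Lemma \ref{L:tangent} is surjective, and
$$
\det\Gamma(\cB)=\det T_1\otimes\det T_2\otimes\det R\Gamma(\cB).
$$
Also $\det R\Gamma(\cB)=t^{-\chi(\cV_i)}\det R\Gamma(\p_i)$. By definition, $\Omega_i$ takes a
unit value on a generator of $\det T_1\otimes\det T_2\otimes\det R\Gamma(\p_i)$.
So its value on a basis of $\Gamma(\cB)$ has valuation $-\chi(\cV_i)$. It follows that
$a_i(D)+\chi(\cV_i)$ is the length of $\Gamma(\cB)/\Lambda$, which proves (a).

For (b), we use \eqref{e:generic} to identify the generic fibres of $\cV_2$ and $\cV_1$ with
$\hat\g_1/(\hat\g_1\cap\hat\g_2)$ and $\hat\g_2/(\hat\g_1\cap\hat\g_2)$. Each $\hat\g_i$ is self-dual
for the Killing form. Hence the coefficient of $t^{-1}$ in $\langle\cdot,\cdot\rangle$ is a perfect
pairing between these spaces, with values in $K(C)$. We claim that it restricts to a pairing
\begin{equation} \label{e:pairing}
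\cV_2\otimes\cV_1\to\cO_{C_K}(-x_1-\dots-x_m).
\end{equation}

Let $x\in C(K)$, and identify the completed local ring of $C_R$ at $x$ with $\cO=K[[z,t]]$.
If $x$ is a marked point, we choose $z$ to be defined over $k$, so that $\Lambda$ kills it.
Let $\xi$ and $\xi'$ be sections of $\cB$ near $x$. Each has the form $\nabla^1-\nabla^2$, for
derivations $\partial$ and $\partial'$ that are $\cO$-linear combinations of elements of $\Lambda$.
We apply Theorem \ref{T:trace} with $M=\g_1\otimes\cO$ and $N=\g_2\otimes\cO$, using the
connections $\nabla^1$, $\nabla^2$ and $\nabla^*$. Then $\xi=a-b$ and $\xi'=a'-b'$, where
$a,a'\in\hat M$ and $b,b'\in\hat N$ act through $\ad$. So the pairing of $\xi$ with $\xi'$ is, up
to sign, the coefficient of $t^{-1}$ in $\tr(\ad a\,\ad b')$. By Theorem \ref{T:trace}(a), this lies
in $K[[z]]$.

Suppose that $x$ is a marked point. Trivialize $E_1$ so that its reduction at $z=0$ is a constant
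Borel subalgebra $\b$. Modulo $z$, both $\nabla^1$ and $\nabla^2$ preserve $\b$, so they differ from
the trivial connection by elements of $\b\otimes K((t))$. Thus they preserve any constant $\b$-stable
full flag in $\g$. By Theorem \ref{T:trace}(b), the pairing lies in $zK[[z]]$. This proves the claim.

As \eqref{e:pairing} is generically perfect, we have $\deg\cV_1+\deg\cV_2\le-md$. Now (b) follows
from Riemann--Roch.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Proposition \ref{P:boundary}, we have $a_1(D)+a_2(D)>0$ for every boundary component $D$.
So Lemma \ref{L:criterion}(a) gives the first assertion.

Integration over $\cM^\circ(F)$, with points weighted by the inverse order of their automorphism
groups, satisfies $\int f_!\psi=\int_{X(F)}\psi$ for densities $\psi\ge0$ on charts of $\cM^\circ$.
Let $\phi\in\cS_{1/2}(f)$, and let $Y^\circ$ be the part of $X\times_\cM X$ lying over $\cM^\circ$.
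By Fubini's theorem,
$$
\int_{\cM^\circ(F)}(f_!|\phi|)^2=\int_{Y^\circ(F)}|\phi|\cdot|\phi|<\infty .
$$
Hence \eqref{e:value} converges absolutely almost everywhere, and $f_!\phi$ is square integrable.
\end{proof}

\begin{remark} \label{R:modality}
Let $m=0$, and consider the finite length sheaves $\cN=\cB/(\p_1+\p_2)$ and
$\cJ=\cB^{\vee\vee}/(\p_1+\p_2)$. They are supported where the relative position of $E_1$ and $E_2$
jumps. The sheaf $\cJ$ is the space of first order deformations of these local singularities, and
$\cN$ is spanned by the directions in which they actually vary. So $\len\cN$ plays the part of a
modality. The bundles $\cB^{\vee\vee}/\p_2$ and $(\p_1+\p_2)/\p_1$ are dual under our pairing, which gives
$$
\chi(\cV_1)+\chi(\cV_2)=-(2g-2)d-\len\cJ+2\len\cN .
$$
This is our counterpart of the formula for the dimension of a stratum in \cite{GG}.
Theorem \ref{T:trace} says that $\len\cN\le\frac12\len\cJ$.
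\end{remark}

\section{On local constancy at very stable bundles} \label{S:verystable}

Throughout this section we assume that $f_1$ takes values in the very stable locus. In order to
apply Lemma \ref{L:criterion}(b), we construct a completion of $Y$ on which vector fields from
$X_1$ can be lifted.

Let $\cW=\bigwedge^n(\g_1\oplus\g_2)$, a vector bundle on $C\times X_1\times X_2$. Choose a reduced
divisor $Z$ on $C$ so large that, over each point of $X_1\times X_2$, no nonzero section of $\cW$
vanishes on $Z$. Let $\cW_Z$ be the direct image on $X_1\times X_2$ of the restriction of $\cW$ to $Z$.
Over $Y$, the graph of the identification $\g_1=\g_2$ has a Pl\"ucker vector $s$, which is a section of
$\cW$. We normalize it so that its component in the trivial bundle $\bigwedge^n\g_1$ is $1$.
Let $s_Z$ be its restriction to $Z$.

Over a discrete valuation ring, $s$ and $s_Z$ have the same order of pole along the special fibre, by
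the choice of $Z$. If $s$ has no pole, then the identification extends, as in Section \ref{S:L2}. So the
affine morphism $s_Z:Y\to\cW_Z$ is proper, and hence finite. Its image lies in an affine hyperplane,
which we view as an open subset of $\mathbb P(\cW_Z)$. Let $Y_0$ be the normalization of
$\mathbb P(\cW_Z)$ in $Y$. Then $Y_0$ is normal, is proper over $X_1\times X_2$, and contains $Y$ as a
dense open subset.

Let $y\in Y_0$, and let $s_\alpha$ be the coordinates of $s_Z$ in a local frame of $\cW_Z$.
Choose $\beta$ and an affine neighbourhood $U$ of $y$ on which all $s_\alpha/s_\beta$ are regular.
Then $\tau=1/s_\beta$ is regular on $U$ and vanishes exactly on the boundary. By normality,
$\bar s=\tau s$ is regular on $C\times U$. It is nonzero on every fibre over $U$, because its
restriction to $Z$ is.

\begin{lemma} \label{L:vanish}
We have $H^1(C\times U,(\p_1+\p_2)/\p_2)=0$.
\end{lemma}

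\begin{proof}
The sheaf in question is $\p_1/(\p_1\cap\p_2)$. Top cohomology commutes with base change, so by
Nakayama's lemma we may restrict to the fibre over a closed point $u\in U$. By Serre duality, we
must then show that a Higgs field $\theta$ on $E_1(u)$ that kills the image of $\p_1\cap\p_2$ is zero.

Where $\bar s\ne0$, it is decomposable and defines a subbundle $\cA\sub\g_1\oplus\g_2$ of rank $n$.
Over $Y$ this is the graph of the identification. So by continuity $\cA$ is Lagrangian for the
difference of the Killing forms, and for $(a,b)$ in any fibre of $\cA$ the operators $\ad a$ and
$\ad b$ have the same characteristic polynomial. Away from the marked points, sections of $\cA$ give
sections of $\p_1\cap\p_2$. Thus, at a general point of $C$, we have $(\theta,0)\in\cA^\perp=\cA$.
Hence $\theta$ is nilpotent, and it is zero because $E_1(u)$ is very stable.
\end{proof}

We use the following property of functorial resolution of singularities, see \cite[Chapter 3]{Ko}
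and \cite[Section 4]{GKK}. Let a smooth variety be the complement of a divisor in a normal variety.
Then there is a log resolution, which is an isomorphism over the smooth variety, such that any locally
defined vector field that is logarithmic at the generic points of the divisor lifts to a logarithmic
vector field. Let $\bar Y\to Y_0$ be such a resolution. It is a completion of $Y$.

\begin{proposition} \label{P:smooth}
The variety $\bar Y$ and all intersections of its boundary components are smooth over $X_1$.
Moreover, $\chi(\cV_2)\ge0$ for every boundary component.
\end{proposition}

\begin{proof}
Let $y$ and $U$ be as above, and let $v_1\in T_1$. By Lemma \ref{L:vanish}, the map
$T_2\to H^1(C\times U,\p_1+\p_2)$ is surjective. So Lemma \ref{L:tangent} gives a vector field
$\partial\in\Gamma(\p_1+\p_2)$ with first component $v_1$.

Locally on $C\times U$, we can alter the lifts $\nabla^i$ by sections of $\p_i$ so that
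$\nabla^1=\nabla^2$. The induced connection on $\cW$ then kills $s$. Restricting to $Z$, we find that
near $y$
$$
\partial s_\alpha=\sum_\gamma c_{\alpha\gamma}s_\gamma,
$$
for some regular functions $c_{\alpha\gamma}$. Therefore $\partial\tau/\tau$ and all
$\partial(s_\alpha/s_\beta)$ are regular near $y$, as are the derivatives of functions on
$X_1\times X_2$. Now $Y_0$ is finite over $\mathbb P(\cW_Z)$. So the $s_\alpha/s_\beta$ and the functions
on $X_1\times X_2$ include a transcendence basis for the function field of any boundary divisor through
$y$. In characteristic zero, their differentials and $d\tau/\tau$ thus generate the logarithmic
$1$-forms at the generic point of that divisor. Hence $\partial$ is logarithmic there, and it lifts to
a logarithmic vector field on $\bar Y$.

We have shown that the logarithmic tangent bundle of $\bar Y$ surjects onto the pullback of $T_{X_1}$.
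This is the first assertion.

Let $D$ be a boundary component, with $R$ as in Section \ref{S:L2}, and choose $U$ to contain the image
of $\Spec R$. The sheaf $(\p_1+\p_2)/\p_2$ formed over $R$ is a quotient of the pullback of the one
formed over $U$, so its $H^1$ vanishes by Lemma \ref{L:vanish}. It has finite colength in $\cV_2$ by
\eqref{e:generic}. Thus $H^1(\cV_2)=0$, and $\chi(\cV_2)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:verystable}]
Take $f_2=f$. Every very stable $E\in\cM(F)$ lifts to an $F$-point of some chart $f_1$ of the very
stable locus. Let $\bar Y$ be the completion constructed above, and let $D$ be a boundary component.

By Propositions \ref{P:boundary}(b) and \ref{P:smooth}, we have $\chi(\cV_1)<0\le\chi(\cV_2)$.
So Proposition \ref{P:boundary}(a) gives $a_1(D)>a_2(D)$. For $\Re\kappa\ge1/2$, it follows that
$$
\Re\big(\kappa a_1(D)+(1-\kappa)a_2(D)\big)\ge\tfrac12\big(a_1(D)+a_2(D)\big)>0 .
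$$
Both hypotheses of Lemma \ref{L:criterion}(b) now hold, and the theorem follows.
\end{proof}

\section{Classification of square integrability}

It remains to treat the cases with $2g-2+m\le0$.

\begin{proof}[Proof of Theorem \ref{T:class}]
One implication is Theorem \ref{T:main}. Suppose that $2g-2+m\le0$, and let $T$ be a split maximal
torus of $G$. We first find a chart $f:X\to\cM$, with $X(F)\ne\varnothing$, such that
$T\sub\Aut f(x)$ for all $x\in X(F)$.

If $g=0$ and $m\le2$, let $E$ be the trivial bundle with Borel subgroups containing $T$, chosen to be
opposite when $m=2$. Then $H^1(\p_E)=0$, so $E:\Spec F\to\cM$ is such a chart.
If $g=1$ and $m=0$, consider the $T$-bundles of degree zero for which all the line bundles associated
to roots are nontrivial. These line bundles have no cohomology, so the stack of such $T$-bundles is
\'etale over $\cM$. It has $F$-points near the trivial bundle, and we take a chart of it through one
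of them.

Let $\phi\in\cS_{1/2}(f)$ be nonnegative, let $\phi(x)>0$ and let $E=f(x)$. The noncompact group $T(F)$
acts properly on $X_E(F)$, and scales the integrand of \eqref{e:value} by a positive character.
So a compact open subset on which the integrand is positive has infinitely many disjoint translates,
each with at least the same mass. Thus $f_!\phi(E)=\infty$. This holds on a nonempty open subset of
$X(F)$, so $\phi\bar\phi$ is not integrable, by Fubini's theorem.
\end{proof}

We finish by noting a limitation of Theorem \ref{T:verystable}. At a stable bundle that is not very
stable, the vanishing in Lemma \ref{L:vanish} can fail. There our results give only the local square
integrability coming from Theorem \ref{T:main}. Boundedness near such bundles is studied in rank $2$
in \cite{BKP}, and we do not decide it here.

\end{document}
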